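\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{alg}{Algorithm}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\N}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\epsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\mis}{\operatorname{mis}}
\newcommand{\PREFIX}{\textsf{PREFIX}}

\title{Learning Gaussian mixtures in polynomial time\\ using conditional samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every mixture of $k$ Gaussians in $\R^d$ can be learned to total variation distance $\eps$ from conditional samples, in time polynomial in $d$, $k$, $1/\eps$ and the logarithm of the range of the parameters. The covariances may be different and exponentially ill-conditioned, and nothing is assumed about separation or weights. The learner uses only a weak kind of conditioning: it fixes the first few coordinates and receives a draw of the next one. From ordinary samples the same problem has statistical query complexity $d^{\Omega(k)}$, and it has no polynomial-time algorithm under standard lattice assumptions.

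The proof has two main parts. The first uses stochastic localization to find polynomially many Gaussians that together dominate the unknown mixture up to a polynomial factor. The second is a polynomial-time improper quadratic Goldreich--Levin algorithm for Gaussian space.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Background: Learning with conditional samples}

In the conditional sampling framework of Canonne, Ron and Servedio~\cite{CRS} and Chakraborty, Fischer, Goldhirsh and Matsliah~\cite{CFGM}, an algorithm names a subset of the domain and obtains a draw from the unknown distribution conditioned on that subset. Many testing problems become exponentially cheaper with this access. The paper~\cite{CRS} closes by proposing two broad directions: structured queries such as subcubes in high dimension, and \emph{learning} in place of testing.

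For many natural classes the obstacle to learning is computation, and the basic example is the class of Gaussian mixtures. A mixture of $k$ Gaussians in $\R^d$ can be learned from $\tilde O(kd^2/\eps^2)$ samples~\cite{ABHLMP}, and in polynomial time when $k$ is fixed~\cite{MV,BS,BDJKKV}. But statistical query algorithms need complexity $d^{\Omega(k)}$~\cite{DKS}, and an algorithm that is polynomial in both $d$ and $k$ would solve lattice problems that are believed to be hard~\cite{BRST,GVV}. We ask whether conditional samples remove this obstacle.

\subsection{The prefix sampling model}

We identify distributions with their densities.

\begin{defn}
Let $D$ be a positive density on $\R^d$. A \emph{$\PREFIX_D$ oracle} takes an index $i\in[d]$ and numbers $x_1,\dots,x_{i-1}$. It returns an independent draw of $X_i$, where $X\sim D$ is conditioned on $X_1=x_1,\dots,X_{i-1}=x_{i-1}$.
\end{defn}

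An ordinary sample costs $d$ calls. On a discrete product domain, the set of points with a given prefix is a subcube, and it is also an interval in the lexicographic order. Prefix queries are thus a special case of both the subcube queries and the interval queries suggested in~\cite{CRS}. Anyone who knows the parameters of a Gaussian mixture can answer them in polynomial time, so the oracle does not solve a hard problem on the learner's behalf.

\subsection{Our results}

Call $D=\sum_{j=1}^k w_j\N(m_j,\Sigma_j)$ \emph{$b$-bounded} if $\|m_j\|\le e^b$ and $e^{-b}I\preceq\Sigma_j\preceq e^bI$ for all $j$. The parameter $b\ge1$ plays the role of a bit length. Running times are measured in the real arithmetic model, with elementary functions, spectral decompositions, and uniform and Gaussian random numbers.

\begin{thm}\label{thm:main}
There is an algorithm which, given $d,k,b,\eps$ and a $\PREFIX_D$ oracle for any $b$-bounded mixture $D$ of $k$ Gaussians in $\R^d$, runs in time $\poly(d,k,b,1/\eps)$. With probability at least $9/10$ it outputs a circuit computing a function $f\ge0$ with $\int|f-D|\le\eps$, together with a sampler for the density $f/\int f$ that runs in expected polynomial time. Neither the circuit nor the sampler uses the oracle.
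\end{thm}

The hypothesis is not itself a Gaussian mixture. The lower bounds cited above hold for arbitrary efficiently computable hypotheses, so Theorem~\ref{thm:main} solves the problem that they show to be hard from ordinary samples. See Table~\ref{tab}.

\begin{table}[ht]\centering\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|}\hline
\bf Covariances & \bf Access & \bf Running time\\\hline
Identity & samples & polynomial \cite{DK,DD}\\
Well-conditioned & samples & quasi-polynomial \cite{PSD}; see also \cite{CKS}\\
Arbitrary & samples & polynomial for fixed $k$ \cite{MV,BS,BDJKKV}\\
Arbitrary & samples & superpolynomial, conditionally \cite{BRST,GVV}\\\hline
Arbitrary & \PREFIX & {\bf polynomial} (Theorem~\ref{thm:main})\\\hline
\end{tabular}
\caption{Learning mixtures of $k$ Gaussians in $\R^d$ without separation.}\label{tab}
\end{table}

\subsubsection{A high-level discussion of the algorithm}

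Let $L$ be about $\log(dkb/\eps)$. We can afford to lose a factor $e^{O(L)}$ in a probability or a correlation, and no more.

The first task is {\bf finding reference Gaussians}: a list whose average $\rho$ satisfies $D\le e^{O(L)}\rho$ on nearly all the mass of $D$. This needs covariances that are correct up to a total error of $O(L)$, summed over all $d$ eigenvalues. We take one sample from a component and observe it through Gaussian noise of decreasing variance. The posterior mean under the mixture then follows the posterior mean under that component, with total squared error $O(L)$ over \emph{all} noise levels. From this we learn enough to reduce the error of a candidate covariance by a constant factor. Computing the posteriors already requires reference Gaussians, and we break this circle by introducing the coordinates of $D$ gradually.

The second task is {\bf weak learning}. Given queries to a bounded function that correlates with some Gaussian near a reference, we find an explicit function that correlates with it. Relative to the reference, such a Gaussian is a superposition of plane waves times a Hermite polynomial of degree $O(L)$. We locate the frequency by a branching search. The polynomial lies in a space of dimension $d^{O(L)}$, which is too large for regression. However, in the right representation it is a sum of products of linear and quadratic forms. We build these one factor at a time, keeping only polynomially many dimensions after each step.

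Finally, {\bf boosting} turns the weak learner into an $L_1$ approximation of $D/\rho$.

\subsection{Related work}

The closest result is that of Liu and Moitra~\cite{LM}, who, following Kakade, Krishnamurthy, Mahajan and Zhang~\cite{KKMZ}, learn every \emph{low-rank} distribution from prefix queries. Their hypothesis is that the conditional laws of the suffix span a space of small dimension. This covers mixtures of product distributions, but it fails for even a single Gaussian with a general covariance. Subcube queries were developed for testing in~\cite{BC,CCKLW}, and were used to learn juntas and decision tree distributions in~\cite{CJLW,BLMT}.

Several of our ingredients have known sources.
\begin{itemize}\itemsep0pt
\item Simulating an evaluation oracle with conditional samples goes back to~\cite{CRS,CFGM} and is also the first step in~\cite{LM}.
\item The observation process is Eldan's stochastic localization~\cite{Eldan}, in the Bayesian form of~\cite{EM}. From ordinary samples, list-decodable covariance estimation~\cite{DKLPP} gives Frobenius error $\poly(k)$, which is too large for our purposes.
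\item The frequency search follows the outline of Goldreich--Levin and Kushilevitz--Mansour~\cite{GL,KM}; see~\cite{Liu} for another Euclidean version. It uses random contractions of tensors as in~\cite{BKS,MSS}.
\item Handling tensors of logarithmic order by repeated projection is an idea of Li and Liu~\cite{LL} and of Diakonikolas and Kane~\cite{DK}.
\item Boosting a query-based Fourier learner is the plan of Jackson's DNF algorithm~\cite{Jackson}.
\end{itemize}
Quadratic Goldreich--Levin algorithms over $\mathbb F_2$ appear in~\cite{TW,ADGG}, and a related quantum problem for Gaussian states is studied in~\cite{ACCLM}. Our proof does not use these results.

\section{Preliminaries}

\subsection{Definitions}

We assume $\eps<1/100$ and set $n=\max\{n_0,\lceil dkb/\eps\rceil\}$ and $L=\ln n$, where $n_0$ is a large absolute constant. We write $\poly$ for $n^{O(1)}$. Constants hidden in the hypotheses of a statement are known to the algorithm, and those in its conclusion depend only on them. The symbol $\asymp$ denotes equality up to absolute constant factors. A component is \emph{heavy} if its weight is at least $1/n$. The other components have total weight at most $\eps$.

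Let $\varphi(u)=\min\{u^2,|u|\}$. For positive definite $A$ and $P$, let $e^{u_1}\ge\dots\ge e^{u_d}$ be the eigenvalues of $A^{-1}P$, and define the \emph{mismatch}
\[\mis(A,P)=\sum_i\varphi(u_i).\]
It is unchanged by a linear change of coordinates and by inverting both matrices.

\begin{defn}
A Gaussian $\N(m,\Sigma)$ is \emph{$\Lambda$-tame for} $\N(c,S)$ if
\[\Sigma\preceq\tfrac32S,\qquad \mis(S,\Sigma)\le\Lambda,\qquad (m-c)^TS^{-1}(m-c)\le\Lambda.\]
A list $\cR$ of Gaussians \emph{$(\Lambda,\theta)$-covers} a Gaussian $N$ if $N=\E_z N_z$ for a random Gaussian $N_z$ which, with probability at least $1-\theta$, is $\Lambda$-tame for some member of $\cR$.
\end{defn}

\begin{fct}\label{fct:dom}
If $\cR$ $(\Lambda,\theta)$-covers $N$ and $\rho$ is the average of $\cR$, then $\int(N-K\rho)_+\le\theta+|\cR|e^{O(\Lambda)}/K$.
\end{fct}
\begin{proof}
In one dimension, $\int\N(m,\lambda)^2/\N(0,1)=(\lambda(2-\lambda))^{-1/2}e^{m^2/(2-\lambda)}$. So $\int N_z^2/\Gamma\le e^{O(\Lambda)}$ when $N_z$ is $\Lambda$-tame for $\Gamma$. Now use $(N_z-K\rho)_+\le|\cR|N_z^2/(K\Gamma)$ and convexity.
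\end{proof}

\subsection{Useful tools}

\paragraph{Hermite analysis.} We use standard facts from~\cite[Chapter 11]{OD}. Let $\gamma=\N(0,I)$ and $e_\xi(x)=e^{\ii\xi\cdot x}$. For $F\in L_2(\gamma)$, let $F^{=j}$ be its Hermite component of degree $j$. The noise operator is $\mathrm T_\varrho F(x)=\E_{g\sim\gamma}F(\varrho x+\sqrt{1-\varrho^2}g)=\sum_j\varrho^jF^{=j}(x)$. Hypercontractivity states that $\|\mathrm T_\varrho F\|_q\le\|F\|_2$ if $\varrho^2(q-1)\le1$. It implies $\|p\|_4\le3^{j/2}\|p\|_2$ for polynomials of degree $j$.

Give complex polynomials the inner product in which monomials are orthogonal and $\|z^\alpha\|^2=\alpha!$. Multiplication by $z_i$ is then adjoint to $\partial_i$, and $\|p\|^2=\E|p(z)|^2$ for a standard complex Gaussian $z$. The map
\[Hp(x)=\E_{g\sim\gamma}\,p(x+\ii g)\]
sends $z^\alpha$ to the Hermite polynomial $\mathrm{He}_\alpha$. It is an isometry into $L_2(\gamma)$, and $\E_\gamma[Hp(x)e^{z\cdot x-z\cdot z/2}]=p(z)$.

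\paragraph{Observation processes.} A \emph{window} is a pair $(Q,y)$ with $Q\succeq0$ and $y\in\R^d$. For an integrable $f\ge0$ let
\[Z_f(Q,y)=\int f(x)\,e^{y\cdot x-x^TQx/2}\,dx,\]
and let $f_{Q,y}$ be the integrand normalized to be a density.

An \emph{observation process} with \emph{anchor} $X$ is a path of windows starting from $(0,0)$. The matrix $Q$ increases along $\poly$ many line segments, and $y=QX+B$, where $B$ is a Brownian motion whose increments have covariance $dQ$. Each segment may depend on the windows at earlier endpoints and on randomness independent of $X$. The likelihood of the path given $X=x$ is proportional to $e^{y\cdot x-x^TQx/2}$. Hence the posterior of $X\sim\pi$ is $\pi_{Q,y}$. Also, if $X\sim N$, then at each stage of the process
\begin{equation}\label{eq:lr}
\E\big[Z_f(Q,y)/Z_N(Q,y)\big]=\textstyle\int f .
\end{equation}

Call a density $\pi$ \emph{admissible} for a Gaussian $N$ if $\pi\ge N/(2n)$ and $\pi$ is at most some multiple of a finite Gaussian mixture. The upper bound serves only to make the moments of $\pi_{Q,y}$ finite and of polynomial growth in $y$. Let
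\[\delta(Q,y)=(\text{mean of }\pi_{Q,y})-(\text{mean of }N_{Q,y}).\]

\begin{lem}\label{lem:budget}
Let $\pi$ be admissible for $N$, and consider an observation process with $X\sim N$.
\begin{enumerate}\itemsep0pt
\item The path integral $V=\int\delta^T\,dQ\,\delta$ satisfies $\E e^{V/8}\le\sqrt{2n}$.
\item At any stage with $Q\succ0$, a draw $x'\sim\pi_{Q,y}$ satisfies $\E\|Q^{1/2}x'-Q^{-1/2}y\|^4\le\poly$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $a$ and $a^N$ be the two posterior means. It\^o's formula gives $d\ln Z_\pi=a\cdot dy-\frac12a^TdQ\,a$, and likewise for $N$. So $\ln(Z_\pi/Z_N)=Y-V/2$, where $Y=\int\delta\cdot(dy-dQ\,a^N)$ is a local martingale with quadratic variation $V$. Thus $e^{Y/2-V/8}=(Z_\pi/Z_N)^{1/2}e^{V/8}$ has expectation at most $1$. Part 1 follows because $Z_\pi/Z_N\ge1/(2n)$.

For part 2, replacing $X\sim N$ by $X\sim\pi$ costs a factor $2n$. Then $(x',Q,y)$ has the law of $(X,Q,y)$, so we must bound $\E\|Q^{-1/2}B\|^4$. The vector $B$ is a sum of $\poly$ many terms $(\Delta Q)^{1/2}g$ with $g\sim\gamma$ and $\Delta Q\preceq Q$. Each contributes at most $\|g\|$ to $\|Q^{-1/2}B\|$.
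\end{proof}

\section{Some useful procedures}

\subsection{The procedure \textsc{Approx-Eval}}

\begin{lem}\label{lem:eval}
Let $D$ be a mixture of $k$ Gaussians. Given $\eta>0$, a point $x$ and $\PREFIX_D$, the procedure \textsc{Approx-Eval} runs in time $\poly(d,k,1/\eta)$ and returns a random number $\hat D(x)\ge0$ such that
\[\int\E\hat D(x)\,dx\le1\qquad\text{and}\qquad\int\E|\hat D(x)-D(x)|\,dx\le\eta.\]
\end{lem}
\begin{proof}
The conditional density $f$ of a coordinate given a prefix is a mixture of $k$ univariate Gaussians. We learn it by a histogram, in the standard way. For $\alpha>0$ there is a step function $s$ with $r=O(k/\alpha^2)$ break points and $\|f-s\|_1\le\alpha$. Use the quantiles of a sample to cut $\R$ into $O(r/\alpha)$ intervals which, with probability $1-\alpha$, all have mass at most $\alpha/r$. Use a second sample to estimate their masses with total expected error $\alpha$. Let $\hat f$ be the resulting histogram, set to zero on the two unbounded intervals.

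On a bounded interval $I$ without a break point, replacing $f$ by its average costs at most $2\int_I|f-s|$. The other intervals have total mass $O(\alpha)$. So $\E\|\hat f-f\|_1=O(\alpha)$ and $\int\hat f\le1$.

Do this independently at each prefix of $x$, with $\alpha$ a small multiple of $\eta/d$, and return $\prod_i\hat f_{x_1,\dots,x_{i-1}}(x_i)$. Both bounds follow by replacing the factors with the true conditional densities one at a time and integrating from the last coordinate to the first.
\end{proof}

\subsection{The procedure \textsc{Window-Sample}}

\begin{lem}\label{lem:window}
The procedure \textsc{Window-Sample} is given $\PREFIX_D$, an explicit mixture $\rho$ of $\poly$ many Gaussians, numbers $K,1/\eta\le\poly$, and a window. It runs in time $\poly$. For every heavy component $N$ of $D$ with $\int(N-K\rho)_+\le4\eta$, there is a density $\pi$, admissible for $N$, with the following property. If $(Q,y)$ comes from an observation process with $X\sim N$, then the expected variation distance between the law of the output and $\pi_{Q,y}$ is $O(n\eta)$, with an absolute constant.
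\end{lem}
\begin{proof}
Draw $x$ from $\rho_{Q,y}$, which is an explicit Gaussian mixture, and accept it with probability $\min\{1,\hat D(x)/(K\rho(x))\}$. Give up and return $0$ after $2nK/\eta^2$ attempts.

Let $f=\E\min\{\hat D,K\rho\}$. An accepted point has law $f_{Q,y}$, and each attempt succeeds with probability $Z_f/(KZ_\rho)$. Put $f^*=\max\{f,N/n\}$ and $\pi=f^*/\int f^*$. Since $\int f^*\le2$, this $\pi$ is admissible. Moreover
\[\int(f^*-f)\le\int\E(D-\hat D)_++\int(N-K\rho)_+\le5\eta.\]
The distance between $f_{Q,y}$ and $\pi_{Q,y}$ is at most $Z_{f^*-f}/Z_{f^*}\le nZ_{f^*-f}/Z_N$, which has expectation at most $5n\eta$ by~\eqref{eq:lr}. By~\eqref{eq:lr} and Markov's inequality, except with probability $O(n\eta)$ we have $Z_f\ge Z_{f^*}/2\ge Z_N/(2n)$ and $Z_\rho\le Z_N/\eta$. In that case we give up with probability at most $e^{-1/\eta}$.
\end{proof}

\section{Finding reference Gaussians}

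In this section we prove the following theorem.

\begin{thm}\label{thm:cover}
Given $\PREFIX_D$, one can compute in time $\poly$ a list of Gaussians which, with probability at least $99/100$, $(O(L),1/n)$-covers every heavy component of $D$.
\end{thm}

Until Section~\ref{sec:homotopy} we work in an idealized setting. We fix a Gaussian $N=\N(m,\Sigma)$ whose precision matrix $P=\Sigma^{-1}$ has its spectrum in $[e^{-n},e^n]$. Anchors are drawn from a mixture in which $N$ has weight at least $1/n$. Whenever the anchor comes from $N$, we can sample exactly from $\pi_{Q,y}$, for one fixed admissible $\pi$. For other anchors the sampler may return anything.

\medskip\noindent{\bf Intuition.} Choose coordinates in which our current guess for $P$ is the identity. At the window $Q=tI$ the posterior covariance under $N$ is $(P+tI)^{-1}$. An eigenvalue $e^u$ of $P$ therefore produces a visible discrepancy for all $t$ between $1$ and $e^u$. Summed over geometrically spaced $t$, the squared discrepancy is of the order of the mismatch, while Lemma~\ref{lem:budget} limits the squared error to $O(L)$. Any one scale may be entirely corrupted, so we correct the guess a little at every scale.

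\subsection{The procedure \textsc{Sweep}}

Let $t_s=8^s$ and
\[g_t(u)=\int_{2t}^{3t}\Big(\frac1{1+r}-\frac1{e^u+r}\Big)dr .\]
This function is increasing in $u$, vanishes at $0$, and has $|g_t|<1/2$. From the integrand,
\begin{equation}\label{eq:g}
|g_t(u)|\asymp\frac{t\,|e^u-1|}{(1+t)(e^u+t)}\asymp\min\{1,|u|\}\,e^{-\operatorname{dist}(\ln t,\,I_u)},
\end{equation}
where $I_u$ is the interval with endpoints $0$ and $u$. Consequently
\begin{equation}\label{eq:gsum}
\sum_{|s|\le4n^2}g_{t_s}(u)^2=O(\varphi(u))\ \text{ for all $u$, and this sum is }\asymp\varphi(u)\text{ if }|u|\le4n^2.
\end{equation}

\begin{alg}[\textsc{Sweep}]
The input is a matrix $A\succ0$, an anchor $X$ and a step size $\alpha\in[0,1/2]$. Set $A_{-4n^2}=A$. For $s=-4n^2,\dots,4n^2$, perform Steps 1--3 in the coordinates $x\mapsto A_s^{1/2}x$, and then Step 4.
\begin{enumerate}\itemsep0pt
\item Continue the observation process of $X$ along a segment to $Q=t_sI$ and then along a segment to $Q=4t_sI$. Record $y$ at these two endpoints only.
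\item Compute an estimate $\hat J_s$ of $J_s=\int_{2t_s}^{3t_s}\E[\operatorname{Cov}(\pi_{tI,y_t})\mid\text{the endpoints}]\,dt$, where $y_t$ is the value of $y$ at $Q=tI$.
\item Let $\hat G_s$ be $\ln\frac{1+3t_s}{1+2t_s}\cdot I-\hat J_s$ with its eigenvalues clipped to $[-1,1]$.
\item Set $A_{s+1}=A_s^{1/2}\exp(\alpha\hat G_s^3)A_s^{1/2}$.
\end{enumerate}
\end{alg}

The path of $Q$ is increasing because $A_{s+1}\succeq A_s/2$. Given the endpoints, $y_t$ is a Brownian bridge independent of $X$. Its covariance is $\sigma_t^2I$, where $\sigma_t^2=(t-t_s)(4t_s-t)/(3t_s)\ge2t_s/3$ for $t\in[2t_s,3t_s]$. In Step~2 we draw $t$ uniformly, draw $y_t$ from the bridge, draw $x',x''$ from $\pi_{tI,y_t}$, and average $\poly$ many independent copies of $t_s(x'-x'')(x'-x'')^T/2$. A sweep with $\alpha=0$ is called \emph{static}.

\begin{lem}\label{lem:sweep}
Let $X\sim N$, $U_s=\ln(A_s^{-1/2}PA_s^{-1/2})$, $G_s=g_{t_s}(U_s)$ and $\cE=\sum_s\|\hat G_s-G_s\|_F^2$. For every constant $c$, a sweep of cost $\poly$ has $\cE=O(L)$ with probability $1-n^{-c}$.
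\end{lem}
\begin{proof}
The Jacobian in $y$ of a posterior mean is the posterior covariance. Let $J_s^N=\int_{2t_s}^{3t_s}(e^{U_s}+tI)^{-1}dt$. Then $J_s-J_s^N=\int_{2t_s}^{3t_s}\E[\nabla_y\delta]\,dt$, where the expectation is over the bridge. Write $y_t$ as its conditional mean plus $\sigma_tg$. Gaussian integration by parts gives $\E\nabla_y\delta=\E[\delta g^T]/\sigma_t$, and Bessel's inequality gives $\|\E[\delta g^T]\|_F^2\le\E\|\delta\|^2$. By Cauchy--Schwarz,
\[\|J_s-J_s^N\|_F^2\le\tfrac32\int_{2t_s}^{3t_s}\E\|\delta\|^2dt .\]

Let $\mathcal G$ be generated by $X$, all recorded endpoints and the randomness of Step~2. The actual path between endpoints is never used, so given $\mathcal G$ it still consists of Brownian bridges. Hence $\sum_s\|J_s-J_s^N\|_F^2\le\frac32\E[V\mid\mathcal G]$. By Jensen's inequality and Lemma~\ref{lem:budget}, $\E\exp(\E[V\mid\mathcal G]/8)\le\sqrt{2n}$. So the sum is $O(L)$ with probability $1-n^{-c}/2$.

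By part 2 of Lemma~\ref{lem:budget}, the estimator in Step~2 has second moment $\poly$. With $\poly$ many copies, $\sum_s\|\hat J_s-J_s\|_F^2\le1$ with probability $1-n^{-c}/2$. Finally, clipping is a projection onto a convex set that contains $G_s$.
\end{proof}

\subsection{Finding the covariance}

We measure progress by the potential
\[\Phi(A)=\ln\det\frac{A+P}2-\frac12\ln\det A-\frac12\ln\det P=\sum_i\ln\cosh(u_i/2)\asymp\mis(A,P).\]
For symmetric $G$ and $U=\ln(A^{-1/2}PA^{-1/2})$ we have
\begin{equation}\label{eq:step}
\Phi(A^{1/2}e^GA^{1/2})\le\Phi(A)-\tfrac12\Tr\big(G\tanh(U/2)\big)+\tfrac12\|G\|_F^2 .
\end{equation}
Indeed, take $A=I$ and let $K=e^{\theta G/2}(e^{\theta G}+P)^{-1}e^{\theta G/2}$, so that $0\preceq K\preceq I$. The first derivative of $\theta\mapsto\Phi(e^{\theta G})$ is $\Tr(G(K-I/2))$. The second is $\Tr(G^2K)-\Tr(GKGK)\le\|G\|_F^2$.

Fix a sufficiently small absolute constant $\alpha>0$. A matrix $A$ and an anchor give two \emph{children}. The first is $A^{1/2}\exp(\alpha\hat G_0)A^{1/2}$, where $\hat G_0$ comes from a static sweep. The second is the last matrix of a sweep with step size $\alpha$.

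\begin{lem}\label{lem:contract}
There is an absolute constant $c_0>0$ such that, if $\Phi(A)\le n^2$ and both sweeps have $\cE=O(L)$, then one child $A'$ has $\Phi(A')\le(1-c_0)\Phi(A)+O(L)$.
\end{lem}
\begin{proof}
Here $c$ and $C$ denote positive absolute constants that do not depend on $\alpha$. Write $M=\mis(A,P)=M_1+M_2$, where $M_1=\sum_i\min\{1,u_i^2\}$ and $M_2=\sum_i(|u_i|-1)_+$. Note that $|u_i|\le2n^2+2$.

\smallskip\noindent{\bf Case 1: $M_1\ge M/2$.} By~\eqref{eq:g}, each of $\Tr(G_0\tanh(U/2))$, $\|G_0\|_F^2$ and $\|\tanh(U/2)\|_F^2$ is $\asymp M_1$. By~\eqref{eq:step}, the first child changes $\Phi$ by at most
\[-c\alpha M_1+C\alpha\sqrt{\cE M_1}+C\alpha^2(M_1+\cE),\]
which is $-\Omega(M)+O(L)$ for small $\alpha$.

\smallskip\noindent{\bf Case 2: $M_2\ge M/2$.} Consider the second sweep. Let $E_s=\hat G_s-G_s$, $Y_2=\sum_s\Tr G_s^2$ and $Y_4=\sum_s\Tr G_s^4$, and let $\|\cdot\|_1$ be the trace norm. Since $\hat G^3-G^3=\hat G^2E+\hat GEG+EG^2$,
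\[\|\hat G_s^3-G_s^3\|_1\le3\|E_s\|_F(\|G_s\|_F+\|E_s\|_F),\qquad\|\hat G_s^3-G_s^3\|_F\le3\|E_s\|_F .\]
Also $\Tr(G_s^3\tanh(U_s/2))\ge c\Tr G_s^4$ by~\eqref{eq:g}. Summing~\eqref{eq:step} over $s$ gives, for small $\alpha$,
\begin{equation}\label{eq:total}
\Phi(A')-\Phi(A)\le-c\alpha Y_4+C\big(\sqrt{\cE Y_2}+\cE\big).
\end{equation}

It remains to compare $Y_2$ and $Y_4$ with $M$. Let $\vartheta_i$ be the total distance travelled during the sweep by the $i$-th largest eigenvalue of $U_s$. An update by $e^G$ moves these eigenvalues by at most $\|G\|_1$ in total. To see this, write $G=G_+-G_-$ and pass from $I$ to $e^{G_+}$ and then to $e^G$. In each of the two steps all eigenvalues move in the same direction, so their total movement is given by the change in log determinant. Therefore
\[\sum_i\vartheta_i\le\alpha\sum_s\|\hat G_s\|_F^2\le2\alpha(Y_2+\cE).\]

The monotonicity of $g_t$ and~\eqref{eq:gsum} give $Y_2\le C\sum_i\varphi(|u_i|+\vartheta_i)\le C(M+2\sum_i\vartheta_i)$. For small $\alpha$ it follows that $Y_2\le C(M+\cE)$ and $\sum_i\vartheta_i\le C\alpha(M+\cE)$.

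If $|u_i|-\vartheta_i\ge1$, then the $i$-th eigenvalue keeps its sign and has absolute value at least $|u_i|-\vartheta_i$ throughout. By~\eqref{eq:g} it contributes at least $c$ to $\Tr G_s^4$ for at least $(|u_i|-\vartheta_i)/\ln8$ values of $s$. So, again for small $\alpha$,
\[Y_4\ge c\Big(M_2-\sum_i\vartheta_i\Big)\ge\frac c4M-C\cE .\]
Thus the right side of~\eqref{eq:total} is $-\Omega(M)+O(\sqrt{LM}+L)=-\Omega(M)+O(L)$.
\end{proof}

We need $O(L)$ such improvements, and each needs a fresh anchor from $N$. Trying all sequences of anchors would take superpolynomial time, so we prune as we go.

\begin{lem}\label{lem:cov}
In time $\poly$ one can compute a list of matrices which, with probability $1-n^{-6}$, contains an $A$ with $\mis(A,P)=O(L)$.
\end{lem}
\begin{proof}
Start with the list $\{I\}$, noting that $\Phi(I)\le n^2$. For a constant $r$ chosen below, repeat the following $O(L)$ times.
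\begin{enumerate}\itemsep0pt
\item Do this $r$ times: draw $n^2$ fresh anchors and replace the list by the children of all its members under all these anchors.
\item Discard the matrices whose spectrum is not contained in $[e^{-3n^2},e^{3n^2}]$.
\item Draw $n^2$ fresh anchors. For each one, run a static sweep on every matrix and select the matrix with the least \emph{score} $\sum_s\|\hat G_s\|_F^2$. Keep only the selected matrices.
\end{enumerate}
The list always has size $n^{O(r)}$. With the required probability, every batch contains an anchor from $N$, and all sweeps with such anchors have $\cE=O(L)$.

Let $\Phi^*\le n^2$ be the least potential in the list before a repetition. After Step~1 the least potential is at most $(1-c_0)^r\Phi^*+O(L)$. It never exceeds $n^2$, so the best matrix survives Step~2. All survivors have $|u_i|\le4n^2$. By~\eqref{eq:gsum}, their scores under an anchor from $N$ lie between $c\Phi-O(L)$ and $C\Phi+O(L)$, for absolute constants $c,C$. So after Step~3 the least potential is at most $(C/c)(1-c_0)^r\Phi^*+O(L)$. Choose $r$ to make this at most $\Phi^*/2+O(L)$.
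\end{proof}

\subsection{Finding the centres}

A matrix with mismatch $O(L)$ may still underestimate the variance of $N$ in a few directions. We cover these directions by translates.

\begin{lem}\label{lem:ideal}
There is an absolute constant $C_0$ with the following property. For every constant $c$, one can compute in time $\poly$, using at most $n^{C_0}$ calls to the sampler, a list that $(O(L),n^{-c})$-covers $N$ with probability $1-n^{-5}$. Every window submitted to the sampler has the law of a stage of an observation process of its anchor.
\end{lem}
\begin{proof}
We apply the construction below to every matrix from Lemma~\ref{lem:cov}, and analyze it for an $A$ with $\mis(A,P)=O(L)$. Choose coordinates in which $A=I$. Let $\lambda_i$ be the eigenvalues of $\Sigma$, and call the $i$-th eigendirection \emph{wide} if $\lambda_i>3/2$. There are $O(L)$ wide directions, and the product of their eigenvalues is $\poly$.

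Let $\Sigma'$ be $\Sigma$ with the wide eigenvalues replaced by $1$. Then $X\sim N$ can be written as $m+z+v$, with independent $z\sim\N(0,\Sigma-\Sigma')$ and $v\sim\N(0,\Sigma')$. The Gaussian $N_z=\N(m+z,\Sigma')$ is $O(L)$-tame for $\N(p,I)$ whenever $\|m+z-p\|^2=O(L)$. So it suffices to list such a centre $p$ for all $z$ outside a set of probability $n^{-c}$.

\smallskip\noindent{\bf Covering all but $1/n$.} A trial draws an anchor and a uniform $t\in[1,2]$, and observes the window $(tI,y_t)$. It estimates the mean $a_t$ of $\pi_{tI,y_t}$ by sampling, and outputs the corresponding estimate of $p_t=(1+t)a_t-y_t$.

Suppose $X\sim N$, and define $p_t^N$ in the same way from $N_{tI,y_t}$. In the $i$-th eigendirection,
\[p_t^N-m=\kappa\,(y_t/t-m),\qquad\kappa=\frac{t(\lambda_i-1)}{1+t\lambda_i}.\]
So $p_t^N-m-z$ is a centred Gaussian with independent coordinates. Its variance is $\kappa^2(\lambda_i+1/t)\le2(\lambda_i-1)^2$ in a direction that is not wide. It is $(1-\kappa)^2(\lambda_i-1)+\kappa^2(1+1/t)=O(1)$ in a wide direction. These variances are $O(1)$ and sum to $O(L)$. Also $p_t-p_t^N=(1+t)\delta$. Together with Lemma~\ref{lem:budget}, this shows that
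\[Y=\int_1^2\|p_t-m-z\|^2dt\qquad\text{satisfies}\qquad\E e^{Y/C}\le\poly\]
for an absolute constant $C$.

Partition the span of the wide directions into unit cubes, which have diameter $O(\sqrt L)$. The sum over cubes of $\Pr[z\in\text{cube}]^{1/2}$ is $\prod_{\text{wide}}O(\lambda_i^{1/4})=\poly$. Hence for some $\theta_0=1/\poly$ the cubes of probability below $\theta_0$ have total probability at most $1/n$. Conditioned on any other cube, Jensen's inequality gives $\E Y=O(L)$. By part 2 of Lemma~\ref{lem:budget}, $\poly$ many samples make the conditional mean squared error in $a_t$ at most $1$. So each trial lands within $O(\sqrt L)$ of $m$ plus this cube with probability at least $\theta_0/(2n)$. After $\poly$ many trials, all of these at most $1/\theta_0$ cubes have a centre, with probability $1-n^{-6}$.

Nothing so far depends on $c$, and we make no more calls to the sampler. This defines $C_0$.

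\smallskip\noindent{\bf Improving the coverage.} Suppose that the set $B$ of those $z$ for which $m+z$ is not within distance $r$ of the list has probability $\theta<1/2$. Replace the list by all points
\[(p_1+p_2)/\sqrt2+(1-\sqrt2)(p_3+p_4)/2\]
with $p_1,\dots,p_4$ in the list. Some pair $z_0,-z_0$ avoids $B$, so $(p_3+p_4)/2$ can be chosen within $r$ of $m$.

Let $z'$ be an independent copy of $z$. If $\Pr_{z'}[(z+z')/\sqrt2\in B]<1/2$, then for some $z'$ both points $(z\pm z')/\sqrt2$ avoid $B$. Taking $p_1,p_2$ to be their centres gives a new point within $2r$ of $m+z$. By hypercontractivity, the remaining $z$ have probability at most $8\|\mathrm T_{1/\sqrt2}\mathbf 1_B\|_3^3\le8\theta^{3/2}$. A constant number of repetitions brings $\theta$ from $1/n$ to $n^{-c}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cover}}\label{sec:homotopy}

Let $\eta=n^{-C_0-7}$. For $X\sim D$ and an independent $g\sim\N(0,1)$, let $D^{i,\sigma}$ be the law of
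\[(X_1,\dots,X_{i-1},X_i+\sigma g).\]
This is a Gaussian mixture with the same weights as $D$, and its \PREFIX{} oracle can be simulated by adding noise to an answer. For $i=1,\dots,d$ in turn, start with $\sigma=2e^b/\eta$, halve $\sigma$ until $\sigma^2\le e^{-b}$, and then set $\sigma=0$. This gives at most $n^2$ \emph{stages}, the last of which is $D$. All their covariances have spectrum in $[e^{-n},e^n]$.

We compute for each stage a list that $(O(L),\eta)$-covers all its heavy components. Suppose we have one for the previous stage, and let $\rho$ be its average. By Fact~\ref{fct:dom}, each heavy component $N^{\rm old}$ of that stage has $\int(N^{\rm old}-K\rho)_+\le2\eta$ for some $K=\poly$. (Before the first stage the dimension is zero and this is trivial.) Let $N$ be the corresponding component of the current stage.
\begin{itemize}\itemsep0pt
\item If $\sigma$ has just decreased, then the conditional variance of the last coordinate has dropped by a factor of at most $4$, and nothing else has changed. So $N\le2N^{\rm old}$ and $\int(N-2K\rho)_+\le4\eta$.
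\item If a coordinate has just been added, then $N$ is within variation distance $\E|X_i|/\sigma\le\eta$ of $N^{\rm old}\otimes\N(0,\sigma^2)$, where the expectation is under that component. So $\int(N-K\rho\otimes\N(0,\sigma^2))_+\le3\eta$.
\end{itemize}
In both cases Lemma~\ref{lem:window} applies. We run the algorithm of Lemma~\ref{lem:ideal} with $c=C_0+7$, drawing anchors from the current mixture and using \textsc{Window-Sample} as the sampler.

Fix a heavy $N$. Compare this run with one in which the calls for anchors from $N$ are answered exactly from $\pi_{Q,y}$. The two runs can be coupled to agree except with probability $O(n^{C_0+1}\eta)\le n^{-5}$. So the new list covers $N$ with probability $1-2n^{-5}$. Its size and tameness parameter are those of Lemma~\ref{lem:ideal} and do not depend on the old list, so nothing grows from one stage to the next. A union bound over stages and components completes the proof.\qed

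\section{A quadratic Goldreich--Levin algorithm for Gaussian space}

In this section, expectations and norms of functions are with respect to $\gamma$. An \emph{evaluator} for $F$ takes a point $x$ and returns a fresh random number of modulus at most $1$ with mean $F(x)$.

\begin{thm}\label{thm:gl}
Suppose that $R:\R^d\to[-1,1]$ is given by an evaluator, and that $|\int R\,dN|\ge1/\poly$ for some Gaussian $N$ that is $O(L)$-tame for $\gamma$. In time $\poly$ one can compute a list of circuits $p:\R^d\to[-1,1]$ such that, with probability at least $1/2$, one of them has $\E[Rp]\ge1/\poly$.
\end{thm}

\subsection{The Hermite expansion of a Gaussian}

Let $f_1,\dots,f_r$ be homogeneous polynomials of degree one or two, with $r=O(L)$. Let $M_i$ be the largest operator norm of multiplication by $f_i$ on homogeneous polynomials of degree at most $\deg(f_1\cdots f_{i-1})$. We call $f_1\cdots f_r$ a \emph{stable product} if $\prod_iM_i\le\poly$. A stable product has norm at most $\poly$.

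\begin{lem}\label{lem:expand}
Let $\|m\|^2,\|\zeta\|^2,\|\Delta\|_F^2=O(L)$ and $\|\Delta\|_{\rm op}\le1/2$, and let $G=\N(m,I+\Delta)/\gamma$. If $|F|\le1$ and $|\E[Fe_\zeta G]|\ge1/\poly$, then $|\E[F\cdot Hp]|\ge1/\poly$ for some stable product $p$.
\end{lem}
\begin{proof}
Let $\beta=m+\ii(I+\Delta)\zeta$, $\ell(z)=\beta\cdot z$ and $q(z)=z^T\Delta z/2$. The function $e_\zeta G$ is in $L_2(\gamma)$, and
\[\E[e_\zeta(x)G(x)e^{z\cdot x-z\cdot z/2}]=\kappa\, e^{\ell(z)+q(z)}\]
for a constant $\kappa$ with $|\kappa|\le1$. Hence $e_\zeta G=\kappa\sum_{j,l}H(q^l\ell^j)/(l!\,j!)$. We factor the $(j,l)$ term as $(q/1)\cdots(q/l)\cdot(\ell/1)\cdots(\ell/j)$ and bound the $M_i$.

Let $a=\lceil\|\Delta\|_F^2\rceil$. The commutator of $q(\partial)$ with multiplication by $q$ is $\frac12\Tr\Delta^2+z^T\Delta^2\partial$. So for $v$ homogeneous of degree $s$,
\[\|qv\|^2\le\|q(\partial)v\|^2+(a/2+s/4)\|v\|^2 .\]
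Here $q(\partial)$ is the adjoint of multiplication by $q$ on degree $s-2$. By induction, multiplication by $q$ has squared norm at most $i(a+i)/2$ on degrees up to $2i-2$. Similarly, multiplication by $\ell$ has squared norm at most $(s+1)\|\beta\|^2$ on degree $s$. Using $\binom{x+y}x\le1.1^x\,11^y$ and $1.1^3/2<2/3$, we obtain
\[\prod_iM_i^2\le2^{-l}\binom{a+l}l\binom{2l+j}j\frac{\|\beta\|^{2j}}{j!}\le11^a\Big(\frac23\Big)^l\frac{(11\|\beta\|^2)^j}{j!}\le\poly\cdot\Big(\frac23\Big)^{j+l}.\]
The terms with $j+l$ above a large multiple of $L$ therefore contribute less than half of the correlation. The other $O(L^2)$ terms are stable products.
\end{proof}

\subsection{Finding the frequency}

For $0<s<1$ define
\[W_s(\xi)=\E_{x'}\Big|\E_x\,R(\sqrt{1-s}\,x'+\sqrt s\,x)\,e^{\ii\sqrt s\,\xi\cdot x}\Big|^2=\sum_j(1-s)^j\|(Re_\xi)^{=j}\|^2 .\]
This is nonincreasing in $s$. It is the mean of a bounded random variable that uses two calls to the evaluator, so we can estimate it to within $1/\poly$.

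\begin{lem}\label{lem:freq}
Suppose $\|\xi\|\le\poly$ and $W_{1/2}(\xi)\ge1/\poly$. In time $\poly$ one can compute a list which, with probability $9/10$, contains a $\xi'$ with $\|\xi-\xi'\|^2=O(L)$.
\end{lem}

The search repeatedly doubles $s$, which also doubles the squared error in the frequency $\sqrt s\,\xi$. The next lemma undoes this growth. The essential point is that $C_1$ does not depend on $C$.

\begin{lem}\label{lem:recenter}
For every constant $c$ there is a $C_1$ such that the following holds for every constant $C$. Let $f$ be real and given by an evaluator. Suppose $|\E[fe_\omega]|\ge n^{-c}$ and $\|\omega\|^2\le CL$. In time $\poly$ one can output a vector $\hat\omega$ that satisfies $\|\hat\omega-\omega\|^2\le C_1L$ with probability $1/\poly$.
\end{lem}
\begin{proof}
Let $\mu=\|\omega\|^2$. We output $0$ with probability $1/2$, so we may assume $\mu>C_1L$. Let $u=\omega/\|\omega\|$. Write $f^{=r}=H(\Theta_r(z,\dots,z))/\sqrt{r!}$ with $\Theta_r$ a symmetric tensor, so that $\sum_r\|\Theta_r\|_F^2\le1$. Then
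\[\E[fe_\omega]=\sum_r\ii^r\sqrt{e^{-\mu}\mu^r/r!}\;\Theta_r(u,\dots,u).\]
By Cauchy--Schwarz and the Poisson tail bound, the terms with $r\notin[\mu/2,2\mu]$ contribute at most $(2e^{-\mu/8})^{1/2}\le n^{-c}/2$. So some $r\in[\mu/2,2\mu]$ has $|\Theta_r(u,\dots,u)|\ge\tau:=n^{-c-1}$. We guess $r$, draw $g_1,\dots,g_{r-1}\sim\gamma$, and consider the vector $v=\Theta_r(g_1,\dots,g_{r-1},\cdot)$.

\smallskip\noindent{\bf The direction of $v$.} Let $J=\lceil2\log_2(1/\tau)\rceil$, and take $C_1$ large enough that $r\ge4J$. Fix an orthonormal basis containing $u$. Let $\nu_j$ be the sum of squares of those entries of $\Theta_r$ that have exactly $j$ indices different from $u$, and let $S=\sum_j\nu_j2^{-j}\ge\tau^2$. Then
\[\sum_jj\nu_j2^{-j}\le JS+J2^{-J}\le2JS.\]
Let $\E'$ denote expectation when the $g_i$ are drawn from $\N(u,I)$, so that $\E'g_ig_i^T=I+uu^T$. Let $v^\perp$ be the part of $v$ orthogonal to $u$. By the symmetry of $\Theta_r$,
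\[\E'\|v^\perp\|^2=\sum_j\frac jr\nu_j2^{r-j}\le\frac{2J}r2^rS,\qquad\E'(v\cdot u)^2=\sum_j\Big(1-\frac jr\Big)\nu_j2^{r-1-j}\ge2^{r-2}S.\]
So $Y=(v\cdot u)^2-\frac r{16J}\|v^\perp\|^2$ has $\E'Y\ge2^{r-3}S\ge\tau^2$.

Under the original law, the likelihood ratio of the shifted law has $L_4$ norm at most $e^{3r/2}$. By hypercontractivity, $\|v\|^2$ has $L_2$ norm at most $3^r$. H\"older's inequality now gives
\[\tau^2/2\le e^{3r/2}\,3^r\Pr[Y\ge\tau^2/2]^{1/4}.\]
Thus with probability $1/\poly$ we have $\|v\|\ge\tau/2$, and the angle between $v$ and $\pm u$ is at most $4\sqrt{J/r}$. Suppose that we also know $\hat v$ with $\|\hat v-v\|\le\tau/n$. We guess the sign and the integer nearest to $\sqrt\mu$, and output that multiple of $\hat v/\|\hat v\|$. Since $\mu\le2r$, the error is $O(\sqrt J)$ with an absolute constant, as required.

\smallskip\noindent{\bf Computing $\hat v$.} Let $g_r\sim\gamma$, and let $\sigma_1,\dots,\sigma_r$ be random signs. Polarization gives
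\[v=\sqrt{r^r/r!}\;\E_{g_r,\sigma}\Big[g_r\,\sigma_1\cdots\sigma_r\,f^{=r}\Big(r^{-1/2}\sum_i\sigma_ig_i\Big)\Big].\]
We approximate $f^{=r}$ by interpolation. For an integer $t\ge2r$ take the nodes $\varrho_l=l/(500t)$, $0\le l\le t$. Let $a_l$ be the coefficient of $\varrho^r$ in the $l$-th Lagrange polynomial. Then $\sum_la_l\varrho_l^j=\mathbf 1[j=r]$ for $j\le t$, and
\[\sum_l|a_l|\le500^r\sum_l\frac{(2t)^t}{l!\,(t-l)!}\le500^r(4e)^t.\]
For $j>t$ this gives $|\sum_la_l\varrho_l^j|\le(4e)^t500^{r-t}\le2^{-t}$. So $\tilde f=\sum_la_l\mathrm T_{\varrho_l}f$ is within $2^{-t}$ of $f^{=r}$ in $L_2$, and it has an unbiased estimator bounded by $e^{O(t)}$.

Substitute this estimator in the formula for $v$ and average $K$ copies. The mean squared error, over the $g_i$ as well, is at most $e^r4^{-t}+de^{O(t)}/K$. For suitable $t=O(L)$ and $K=\poly$, the event $\|\hat v-v\|>\tau/n$ is less than half as likely as the event $Y\ge\tau^2/2$.
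\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:freq}]
We first show that for every $\zeta$,
\begin{equation}\label{eq:near}
W_{s/2}(\xi+\zeta)\ge e^{-s\|\zeta\|^2}W_s(\xi).
\end{equation}
Let $F=(Re_\xi)(\sqrt{1-s}\,x'+\sqrt{s/2}\,(x_1+x_2))$. The left side equals $\E_{x',x_1}|\E_{x_2}Fe^{\ii\sqrt{s/2}\,\zeta\cdot(x_2-x_1)}|^2$. Move $\E_{x_1}$ inside the square by Jensen's inequality, and use that $x_2-x_1$ is independent of $x_1+x_2$. This proves~\eqref{eq:near}.

Let $\tau$ be the given lower bound on $W_{1/2}(\xi)$, and take $C_1$ from Lemma~\ref{lem:recenter} for correlation $\sqrt{\tau/8}$. Put $\tau'=\tau e^{-C_1L}$, choose $C_2$ with $e^{-C_2L/4}\le\tau'/4$, and let $C_3=2(C_1+C_2)$. As $s$ runs through powers of two, we maintain a list of size at most $4/\tau'$ containing a $\xi'$ with $s\|\xi-\xi'\|^2\le C_3L$. The list $\{0\}$ works for some $s=1/\poly$, and we stop at $s=1/2$.

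To pass from $s/2$ to $s$, repeat the following $\poly$ many times for each listed $\xi'$. Draw $x'$, apply Lemma~\ref{lem:recenter} with $C=2C_3$ to the real and imaginary parts of $x\mapsto(Re_{\xi'})(\sqrt{1-s}\,x'+\sqrt s\,x)$, and record the candidates $\xi'+\hat\omega/\sqrt s$. Since $W_s(\xi)\ge\tau$, with probability at least $\tau/2$ one of the two parts has correlation at least $\sqrt{\tau/8}$ with $e_\omega$, where $\omega=\sqrt s(\xi-\xi')$. So with probability $1-1/n$ some candidate $\xi''$ has $s\|\xi-\xi''\|^2\le C_1L$. By~\eqref{eq:near}, $W_{s/2}(\xi'')\ge\tau'$.

Estimate $W_{s/2}$ at every candidate to within $\tau'/4$, with total failure probability $1/n$. Keep the candidates with estimate at least $3\tau'/4$. Among them choose a maximal subset $\xi_1,\dots,\xi_K$ with $s\|\xi_i-\xi_j\|^2\ge C_2L$ for $i\ne j$. By maximality, some $\xi_i$ has $s\|\xi-\xi_i\|^2\le C_3L$.

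The unit vectors $e_{\sqrt{s/2}\,\xi_i}$ have pairwise inner products at most $\tau'/4$, so their Gram matrix has norm at most $1+K\tau'/4$. Therefore $K\tau'/2\le\sum_iW_{s/2}(\xi_i)\le1+K\tau'/4$, which gives $K\le4/\tau'$.
\end{proof}

\subsection{Finding the polynomial}

\begin{lem}\label{lem:grow}
Suppose that $F$ is given by an evaluator and $|\E[F\cdot H(f_1\cdots f_r)]|\ge1/\poly$ for some stable product. In time $\poly$ one can compute circuits for a list of homogeneous polynomials of degree $O(L)$ such that, with probability $9/10$, one of them has $\|v\|\le2$ and $|\E[F\cdot Hv]|\ge1/\poly$.
\end{lem}
\begin{proof}
We try all $2^{O(L)}$ possibilities for $r$ and the degrees of the $f_i$. Define the positive semidefinite Hermitian form
\[\cQ(v)=\E_{x'}\Big|\E_x\,F\Big(\frac{x+x'}{\sqrt2}\Big)Hv(x)\Big|^2 .\]
By Bessel's inequality its trace is at most $1$. Let $v$ and $w$ be homogeneous with $\deg(vw)=j$. The generating function of the Hermite polynomials shows that the conditional expectation of $Hv(x)Hw(x')$ given $(x+x')/\sqrt2$ is $2^{-j/2}H(vw)$. So by Cauchy--Schwarz,
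\begin{equation}\label{eq:split}
|\E[F\cdot H(vw)]|\le2^{j/2}\sqrt{\cQ(v)}\;\|w\| .
\end{equation}

\smallskip\noindent{\bf The algorithm.} Let $\theta=1/\poly$ be chosen below, and let $\mathcal V_0$ be the constants. For $i=1,\dots,r$, let $\mathcal U_i$ be spanned by the products of $\mathcal V_{i-1}$ with the monomials of degree $\deg f_i$. On $\mathcal U_i$ compute a Hermitian norm $\|\cdot\|_*$ and a Hermitian form $\cQ_*$ such that
\begin{equation}\label{eq:forms}
\tfrac12\|v\|^2\le\|v\|_*^2\le2\|v\|^2,\qquad|\cQ_*(v)-\cQ(v)|\le\theta\|v\|_*^2 .
\end{equation}
Let $\mathcal V_i$ be spanned by the eigenvectors of $\cQ_*$, relative to $\|\cdot\|_*$, with eigenvalue at least $2\theta$. Output a $*$-orthonormal basis of $\mathcal V_r$.

On $\mathcal V_i$ we have $\cQ(v)\ge\theta\|v\|^2/2$, so $\dim\mathcal V_i\le2/\theta$; we abort if this bound fails. Each basis vector is a linear combination of monomials times earlier basis vectors. So one circuit of size $\poly$ computes them all.

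For~\eqref{eq:forms}, let $\|v\|_*^2$ be the average of $|v(z)|^2$ over $\poly$ many complex Gaussian points. Let $\cQ_*$ be the Hermitian part of an empirical version of $\cQ$, with two independent copies of $x$ for each $x'$. In an orthonormal basis of $\mathcal U_i$, the entries of both one-sample estimators have variance $e^{O(r)}$, by hypercontractivity and $|F|\le1$. Chebyshev's inequality then gives~\eqref{eq:forms} for all $i$ with probability $9/10$.

\smallskip\noindent{\bf Correctness.} Let $p_0=1$, and let $p_i$ be the $*$-orthogonal projection of $p_{i-1}f_i\in\mathcal U_i$ onto $\mathcal V_i$. Then $\|p_i\|\le2^iM_1\cdots M_i$. The discarded part $v_i=p_{i-1}f_i-p_i$ has
\[\cQ(v_i)\le3\theta\|v_i\|_*^2\le6\theta\,(2^{i-1}M_1\cdots M_i)^2 .\]
We have $f_1\cdots f_r-p_r=\sum_iv_if_{i+1}\cdots f_r$ and $\|f_{i+1}\cdots f_r\|\le M_{i+1}\cdots M_r$. So~\eqref{eq:split} gives
\[|\E[F\cdot H(f_1\cdots f_r-p_r)]|\le r\,4^r\sqrt{6\theta}\prod_iM_i\le\sqrt\theta\cdot\poly,\]
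where the last factor does not depend on $\theta$. Choose $\theta$ to make this at most half of the given correlation. Now $p_r$ has norm $\poly$ and lies in a space of dimension $\poly$, so one of the output vectors has correlation $1/\poly$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gl}}

Let $N=\N(m,\Sigma)$, and call an eigenvalue $\lambda$ of $\Sigma$ \emph{narrow} if $\lambda<1/2$. In one dimension,
\[\frac{\N(0,\lambda)(x)}{\N(0,1)(x)}=\lambda^{-1/2}\,\E_{\xi\sim\N(0,1/\lambda-1)}\,e^{\ii\xi x}.\]
Let $I+\Delta$ be $\Sigma$ with the narrow eigenvalues replaced by $1$, and let $G=\N(m,I+\Delta)/\gamma$. Then
\[N/\gamma=\kappa\,\E_\xi[e^{-\ii\xi\cdot m}e_\xi]\,G,\qquad\kappa=\prod_{\text{narrow}}\lambda^{-1/2}\le\poly,\]
for a Gaussian vector $\xi$ with $\E\|\xi\|^2\le d\kappa^2$. Since $|\E[Re_\xi G]|\le1$ for every $\xi$, Markov's inequality shows that some $\xi$ with $\|\xi\|\le\poly$ has $|\E[Re_\xi G]|\ge1/\poly$.

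By tameness, $m$ and $\Delta$ satisfy the hypotheses of Lemma~\ref{lem:expand}. That lemma with $F=Re_\xi$ and $\zeta=0$ shows that $Re_\xi$ has Hermite weight $1/\poly$ in some degree $O(L)$. Hence $W_{1/2}(\xi)\ge1/\poly$, and Lemma~\ref{lem:freq} lists a $\xi'$ with $\|\xi-\xi'\|^2=O(L)$. Apply Lemma~\ref{lem:expand} again, with $F=Re_{\xi'}$ and $\zeta=\xi-\xi'$. It follows that running Lemma~\ref{lem:grow} for every listed frequency produces a $v$ with $\|v\|\le2$ and $|\E[Re_{\xi'}Hv]|\ge1/\poly$.

Replace $Hv(x)$ by the average $\tilde v(x)$ of $v(x+\ii g_l)$ over $K$ fixed random points $g_l\sim\gamma$. Then $\E\|\tilde v-Hv\|^2\le2^{\deg v}\|v\|^2/K$. For $K=\poly$, with probability $9/10$ we keep half of the correlation and have $\|\tilde v\|\le3$. One of the functions $\pm\operatorname{Re}(e_{\xi'}\tilde v)$, $\pm\operatorname{Im}(e_{\xi'}\tilde v)$ then has correlation at least some known $\tau=1/\poly$ with $R$. Clipping it to $[-18/\tau,18/\tau]$ loses at most $\tau/2$. Rescale the clipped function to $[-1,1]$.\qed

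\section{Learning the mixture}

We now prove Theorem~\ref{thm:main}, with error $7\eps$; rescaling $\eps$ gives the statement. The method is Frank--Wolfe descent on a smoothed $L_1$ loss.

Compute the list $\cR$ of Theorem~\ref{thm:cover}, and let $\rho$ be its average. Let $\hat D$ come from \textsc{Approx-Eval} with $\eta=\eps$. Write $\langle f,g\rangle=\int fg\,d\rho$ and $\psi(t)=\sqrt{t^2+\eps^2}$, so that $|\psi'|\le1$ and $0\le\psi''\le1/\eps$. Define
\[\Psi(h)=\int\E\,\psi\big(\hat D/\rho-h\big)\,d\rho,\qquad R_h(x)=\E\,\psi'\big(\hat D(x)/\rho(x)-h(x)\big).\]
If $h$ is given by a circuit, one call to \textsc{Approx-Eval} gives an evaluator for $R_h$. By convexity,
\begin{equation}\label{eq:convex}
\Psi(g)\ge\Psi(h)-\langle R_h,g-h\rangle .
\end{equation}
Let $\tau=1/\poly$ be the correlation that Theorem~\ref{thm:gl} guarantees when $|\int R\,dN|\ge\eps$ and $N$ is as tame as in Theorem~\ref{thm:cover}. Put $B=3|\cR|/\tau$ and $\lambda=\eps^2/(8B^2)$.

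\begin{alg}[\textsc{Learn-Mixture}]
Start with $h=0$ and repeat the following at most $\lceil8/(\lambda\eps)\rceil+1$ times.
\begin{enumerate}\itemsep0pt
\item For each $\Gamma\in\cR$, run the algorithm of Theorem~\ref{thm:gl} $n$ times on $R_h$, in coordinates in which $\Gamma$ is standard. Each circuit $p$ that it lists gives a candidate $g=(3/\tau)\,\Gamma p/\rho$. Add the candidate $g=0$.
\item Estimate $\langle R_h,g-h\rangle$ to within $\eps/4$ for every candidate $g$.
\item If some estimate is at least $3\eps/4$, replace $h$ by $h+\lambda(g-h)$ for that $g$. Otherwise stop and output $f=\rho\cdot\max\{h,0\}$.
\end{enumerate}
\end{alg}

Every candidate is bounded by $B$, and hence so is $h$. Thus Step~2 takes time $\poly$, with failure probability $2^{-n}$ per estimate. The function $h$ is a linear combination of $\poly$ many explicit circuits. With probability at least $9/10$ the cover is correct, all estimates are accurate, and every batch of $n$ runs whose hypothesis holds contains a successful run. We assume all this.

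\medskip\noindent{\bf Termination.} An update changes $\Psi$ by at most
\[-\lambda\eps/2+\lambda^2(2B)^2/(2\eps)=-\lambda\eps/4.\]
Since $0\le\Psi$ and $\Psi(0)\le1+\eps\le2$, the algorithm stops within the allotted number of rounds.

\medskip\noindent{\bf Correctness.} We show that the algorithm does not stop while $\Psi(h)>6\eps$. Write each heavy component as $\E_zN_z$ according to the cover, and let $D'\le D$ be the part of $D$ made up of the tame pieces. Then $\int(D-D')\le2\eps$, so $\Psi(D'/\rho)\le4\eps$. By~\eqref{eq:convex},
\[\int R_h\,dD'-\langle R_h,h\rangle>2\eps .\]
If $-\langle R_h,h\rangle\ge\eps$, the candidate $g=0$ passes Step~3. Otherwise $\int R_h\,dD'\ge\eps$, so $\int R_h\,dN_z\ge\eps$ for some $N_z$ that is tame for some $\Gamma\in\cR$. Theorem~\ref{thm:gl} then provides a candidate with $\langle R_h,g\rangle\ge3$. By~\eqref{eq:convex} with $g=0$ we have $\langle R_h,h\rangle\le\Psi(0)\le2$, so this candidate passes Step~3.

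When the algorithm stops, therefore,
\[\int|f-D|\le\int|\rho h-D|\le\Psi(h)+\int\E|\hat D-D|\le7\eps .\]
To sample from $f/\int f$, draw $x\sim\rho$ and accept it with probability $\max\{h(x),0\}/B$. The expected number of attempts is $B/\int f\le2B$. This proves Theorem~\ref{thm:main}.\qed

\section{Conclusion}

Conditioning on prefixes suffices to learn arbitrary Gaussian mixtures in polynomial time, although the problem is believed to be intractable from ordinary samples. The exponent of our running time is large, and we have not tried to reduce it.

Three questions remain. Can the hypothesis be made a mixture of polynomially many Gaussians? Is there a polynomial-time learner with error $O(\mathrm{opt})+\eps$ when $D$ is only $\mathrm{opt}$-close to a mixture? Finally, Theorem~\ref{thm:gl} treats exponentials of quadratic polynomials, and a version for higher degrees might extend the method to mixtures of other exponential families.

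\end{document}
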